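\documentclass[a4paper,12pt]{article}
\usepackage{amsmath, amssymb, amsthm}

\begin{document}

\def\MM{{\mathcal M}}\def\PM{{\mathcal{PM}}}\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}\def\C{{\mathbb C}}\def\S{{\mathbb S}}
\def\SL{{\rm SL}}

\title{\bf Homomorphisms between mapping class groups: the range of rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove that, for $\rho \ge 8$, every homomorphism from the pure mapping class group of a surface of genus $\rho$ to the mapping class group of a surface of genus $\le (\rho-1)\,2^{\rho-2}(2^{\rho-1}-1)$ is induced by disjoint embeddings. The bound is optimal up to a factor which tends to $8$.
\end{abstract}

\bigskip\noindent
By a {\it surface} we mean a compact connected oriented surface $\Sigma$ with a finite, possibly empty, set of marked interior points, the {\it punctures}. Its interior, with the punctures removed, is denoted by $\Sigma^\circ$. The {\it mapping class group} $\MM(\Sigma)$ consists of the isotopy classes of orientation preserving homeomorphisms that fix the boundary pointwise and permute the punctures. The classes that fix each puncture form the {\it pure} subgroup $\PM(\Sigma)$. Background on these groups can be found in \cite{FarMar}. Our subject is the homomorphisms between them.

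\bigskip\noindent
A {\it multi-embedding} of $\Sigma$ in $\Sigma'$ is a finite family of topological embeddings $\iota_1,\dots,\iota_k: \Sigma^\circ \to \Sigma'^\circ$ with disjoint images. They may reverse the orientation, and $k=0$ is allowed. A compactly supported homeomorphism $h$ of $\Sigma^\circ$ then determines a homeomorphism $h'$ of $\Sigma'$, equal to $\iota_j h \iota_j^{-1}$ on the image of $\iota_j$ and to the identity elsewhere. A homomorphism $\varphi: \PM(\Sigma) \to \MM(\Sigma')$ is {\it induced by the multi-embedding} if it always sends the class of $h$ to the class of $h'$.

\bigskip\noindent
Let $\rho$ and $\rho'$ be the genera of $\Sigma$ and $\Sigma'$. How large must $\rho'$ be before a homomorphism of another kind appears? After the results of Harvey and Korkmaz \cite{HarKor} for $\rho'<\rho$ and of Castel \cite{Caste} for $\rho' \le \rho+1$, Aramayona and Souto \cite{AraSou} showed that no such homomorphism to $\PM(\Sigma')$ exists if $\rho \ge 6$ and $\rho' \le 2\rho-2$. De Pool \cite{DePoo} reached the same conclusion for $\rho \ge 4$ and $\rho' \le 6 \cdot 2^{\rho-4}$, which is the widest range known to us. In the other direction, coverings give examples with $\rho'$ of order $\rho\, 4^\rho$. We show that this is the true order of magnitude.

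\bigskip\noindent
{\bf Theorem 1.} {\it Let $\Sigma$ be a surface of genus $\rho \ge 8$, and let $\Sigma'$ be a surface of genus
\[
\rho' \le (\rho-1)\, 2^{\rho-2} (2^{\rho-1}-1)\,.
\]
Then every homomorphism $\varphi: \PM(\Sigma) \to \MM(\Sigma')$ is induced by a multi-embedding.}

\bigskip\noindent
{\bf Remark.} The conclusion fails for $\rho'=(\rho-1)4^\rho+1$ as soon as $\Sigma$ has a puncture or a boundary component. The example is the classical lifting construction (see \cite{IvaMcC, ArLeSo}). The group $\PM(\Sigma)$ maps to the mapping class group of a closed surface $\bar\Sigma$ of genus $\rho$ with one base point. Let $\Sigma'$ be the covering of $\bar\Sigma$ with deck group $D=H_1(\bar\Sigma;\Z/2\Z)$; it has genus $(\rho-1)4^\rho+1$. Taking the lifts that fix a chosen preimage of the base point gives $\varphi: \PM(\Sigma) \to \MM(\Sigma')$. Every character of $D$ occurs in $H_1(\Sigma';\C)$, and the lift of a non-separating Dehn twist exchanges some of the isotypic summands. So this lift is not unipotent on homology, as it would be if $\varphi$ were induced by a multi-embedding.

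Hence the least genus in which a homomorphism of another kind exists lies between $(\frac18-o(1))\,\rho\,4^\rho$ and $\rho\,4^\rho$. We do not determine its exact value. Note also that Theorem 1 puts no condition on the number of punctures of $\Sigma'$, and that the image of $\varphi$ is not assumed to be pure.

\bigskip\noindent
An embedding of a closed surface in a connected surface is a homeomorphism. So Theorem 1 has the following consequence.

\bigskip\noindent
{\bf Corollary 2.} {\it Let $\rho$ and $\rho'$ be as in Theorem 1, and assume that $\Sigma$ is closed and has no puncture. Then every non-trivial homomorphism $\MM(\Sigma) \to \MM(\Sigma')$ is an isomorphism induced by a homeomorphism $\Sigma \to \Sigma'$.}

\bigskip\noindent
The proof uses a sharp form of the main result of Paris's paper \cite{Paris} on small index subgroups. There, a Dehn twist is controlled through the small permutation representations of the subgroups that commute with it, and a contradiction is drawn from a braid relation. Here the permuted objects are the circles along which the image of a Dehn twist twists. That action was already used in \cite{AraSou} and \cite{DePoo}. What we add is a bound on the number of these circles (Proposition 9 and Corollary 10), an argument which excludes rotations once the circles are fixed (Case 2 below), and a lower bound for the finite groups generated by images of twists (Lemma 11). The computation in Lemma 11 resembles Case 2 of the proof in \cite{Paris}.

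\bigskip\noindent
We begin with the results that we quote. A circle is {\it essential} if it does not bound a disk with at most one puncture, and $\tau_a$ denotes the Dehn twist along $a$. A {\it multitwist} is a product of powers of twists along pairwise disjoint circles, possibly parallel to the boundary. The identity counts as a multitwist, and a product of two commuting multitwists is a multitwist.

\bigskip\noindent
{\bf Proposition 3} (see \cite{FarMar, Korkm}). {\it Let $Y$ be a surface of genus $\ge 2$ without punctures.
\begin{enumerate}
\item
Twists along disjoint circles commute. If $a$ and $b$ cross exactly once, then $\tau_a\tau_b\tau_a=\tau_b\tau_a\tau_b$.
\item
$\MM(Y)$ is generated by twists along non-separating circles. It acts transitively on these circles, and on the pairs of circles that cross once. Any two non-separating circles are joined by a sequence of circles in which consecutive terms cross once.
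\item
$H_1(\MM(Y))$ is finite, and it is trivial if the genus is $\ge 3$.
\end{enumerate}}

\bigskip\noindent
The next theorem is the sharp form of the main result of \cite{Paris}.

\bigskip\noindent
{\bf Theorem 4} (Berrick, Gebhardt, Paris \cite{BeGePa}). {\it Let $Y$ be a surface of genus $r \ge 3$, without punctures and with any number of boundary components. Then the least index of a proper subgroup of $\MM(Y)$ is $2^{r-1}(2^r-1)$.}

\bigskip\noindent
{\bf Theorem 5} (De Pool \cite{DePoo}). {\it Let $\Sigma$ be a surface of genus $\ge 4$, and let $\Sigma'$ be any surface. A homomorphism $\PM(\Sigma) \to \PM(\Sigma')$ which sends every multitwist to a multitwist is induced by a multi-embedding.}

\bigskip\noindent
We call a surface $Z$ {\it hyperbolic} if it has no boundary and $\chi(Z^\circ)<0$. A {\it multicurve} in $Z$ is a set $C$ of isotopy classes of essential circles that have disjoint representatives. The components of $Z \setminus C$ are viewed as hyperbolic surfaces, each side of a circle of $C$ being a new puncture. A mapping class that preserves $C$ and one of these components induces a mapping class of the component. If a class preserves each circle of $C$ with its two sides, and induces the identity on all the components, then it is a multitwist along $C$ (see \cite{FarMar}).

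\bigskip\noindent
{\bf Proposition 6.} {\it Let $Z$ be a hyperbolic surface.
\begin{enumerate}
\item
{\rm (Ivanov \cite{Ivano})} An infinite subgroup of $\MM(Z)$ that preserves no non-empty multicurve contains a pseudo-Anosov element.
\item
{\rm (McCarthy \cite{McCar})} A pseudo-Anosov element generates a finite index subgroup of its centralizer.
\item
{\rm (Ivanov \cite{Ivano})} Let $f \in \MM(Z)$ act trivially on $H_1(Z^\circ;\Z/m\Z)$, where $m \ge 3$. If a positive power of $f$ is a multitwist, then $f$ is a multitwist.
\item
{\rm (Kerckhoff \cite{Kerck})} A finite subgroup of $\MM(Z)$ is realized by isometries of a complete hyperbolic metric of finite area on $Z^\circ$, hence by automorphisms of a closed Riemann surface of the same genus. In particular, it is cyclic if it fixes a puncture.
\item
{\rm (Maclachlan \cite{Macla})} An abelian group of automorphisms of a closed Riemann surface of genus $r \ge 2$ has order $\le 4r+4$.
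\end{enumerate}}

\bigskip\noindent
{\bf Lemma 7.} {\it Let $Z$ be a hyperbolic surface, and let $H_1,\dots,H_k$ be pairwise commuting subgroups of $\MM(Z)$ whose product preserves no non-empty multicurve. Then at most one of the $H_i$ is not virtually cyclic.}

\bigskip\noindent
{\bf Proof.} We may assume that the product is infinite. It then contains a pseudo-Anosov element $p=p_1\cdots p_k$, with $p_i \in H_i$. The $p_i$ commute with each other, so one of them, say $p_1$, has infinite order. It commutes with $p$, so it shares a non-trivial power with $p$ by Proposition 6.2, and is pseudo-Anosov. The groups $H_2,\dots,H_k$ lie in its centralizer, which is virtually cyclic. \qed

\bigskip\noindent
From here to the end of Lemma 11, $\Sigma$ is a surface of genus $\rho \ge 8$ without punctures, $\Sigma'$ is a hyperbolic surface of {\it arbitrary} genus $\rho'$, and $\psi: \MM(\Sigma) \to \MM(\Sigma')$ is a homomorphism. We write $f_a=\psi(\tau_a)$. For a subsurface $Y$ of $\Sigma$, we also write $\psi$ for the composition $\MM(Y) \to \MM(\Sigma) \to \MM(\Sigma')$. For a non-separating circle $a$, we denote by $\Sigma_a$ the complement of an open annulus around $a$. It has genus $\rho-1$, and it has two boundary components $a^+$ and $a^-$ isotopic to $a$.

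\bigskip\noindent
The following lemma is due to Bridson \cite{Brids}; for its first part see also Putman \cite{Putma}. The proof is short, so we include it.

\bigskip\noindent
{\bf Lemma 8.} {\it
\begin{enumerate}
\item
Let $Y$ be a surface of genus $\ge 2$ without punctures, let $c$ be a boundary component of $Y$, and let $K$ be a finite index subgroup of $\MM(Y)$. Every homomorphism $\theta: K \to \Q$ vanishes on the powers of $\tau_c$ that lie in $K$.
\item
For every essential circle $c$ of $\Sigma$, some positive power of $f_c$ is a multitwist.
\end{enumerate}}

\bigskip\noindent
{\bf Proof.} Let $z \in K$ be a power of $\tau_c$, and let $d$ be the index of $K$. Since $z$ is central in $\MM(Y)$, the transfer $H_1(\MM(Y)) \to H_1(K)$ sends its class to the class of $z^d$. The first group is finite, thus $\theta(z)=0$.

For the second part, choose a subsurface $Y$ of genus $\ge 2$ with a boundary component isotopic to $c$. The group $\psi(\MM(Y))$ centralizes $f_c$, so it preserves the canonical reduction system of $f_c$. Suppose that a power of $f_c$ induces a pseudo-Anosov class $p$ on a complementary component. By Proposition 6.2, a finite index subgroup of $\MM(Y)$ preserves this component and acts on it through $\langle p \rangle \simeq \Z$. Some power of $\tau_c$ has non-zero image in $\Z$, which contradicts the first part. The Nielsen--Thurston classification now gives the result. \qed

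\bigskip\noindent
Write a positive power of $f_c$ as a multitwist along a multicurve, all the exponents being non-zero. This multicurve is the canonical reduction system of $f_c$, and we denote it by $\Phi(c)$. It is empty exactly when $f_c$ has finite order. We have $\Phi(g(c))=\psi(g)(\Phi(c))$ for all $g \in \MM(\Sigma)$. If $c$ and $c'$ are disjoint, then $\Phi(c) \cup \Phi(c')$ is a multicurve. The next proposition, which is our main step, limits the overlaps between these multicurves. Its proof rests on the fact that a circle has only two sides.

\bigskip\noindent
{\bf Proposition 9.} {\it Let $Y_1,\dots,Y_k$ be pairwise disjoint subsurfaces of $\Sigma$ of genus $\ge 2$, and let $c_i$ be a boundary component of $Y_i$. Assume that a circle $\gamma$ belongs to $\Phi(c_i)$ for all $i$. Then $k \le 2$. If $k=2$, then both sides of $\gamma$ lie in components of $\Sigma' \setminus \Phi(c_1)$ of positive genus.}

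\bigskip\noindent
{\bf Proof.} The groups $\psi(\MM(Y_i))$ pairwise commute. Their product $H$ centralizes each $f_{c_i}$, thus it preserves the multicurve $\bigcup_i \Phi(c_i)$. Among the multicurves that contain this one and are preserved by a finite index subgroup of $H$, choose a maximal one, $C$. Choose finite index subgroups $K_i \subset \MM(Y_i)$ whose images fix every puncture of $\Sigma'$ and both sides of every circle of $C$. The product of the $\psi(K_i)$ has finite index in $H$. By the choice of $C$, it preserves no non-empty multicurve in any component of $\Sigma' \setminus C$.

Let $s \in \{+,-\}$ be a side of $\gamma$, and let $Z_s$ be the component of $\Sigma' \setminus C$ on that side. It may happen that $Z_+=Z_-$. Let $Z_s^\partial$ be obtained from $Z_s$ by turning the puncture $s$ into a boundary circle, and let $t_s$ be the twist along this circle. We have a central extension
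\[
1 \to \langle t_s \rangle \simeq \Z \to \PM(Z_s^\partial) \to \PM(Z_s) \to 1\,.
\]
Let $K_{i,s}$ be the image of $K_i$ in $\PM(Z_s)$, and let $\tilde K_{i,s}$ be its preimage in $\PM(Z_s^\partial)$. We say that $i$ is {\it good for} $s$ if, possibly after replacing $K_i$ by a finite index subgroup, there is a homomorphism $\theta_s: \tilde K_{i,s} \to \Q$ with $\theta_s(t_s)=1$.

If $K_{i,s}$ is virtually cyclic, then $i$ is good for $s$. Indeed, we can make $K_{i,s}$ cyclic; then $\tilde K_{i,s}$ is abelian, and $t_s$ has infinite order in it. So, by Lemma 7, at most one index is not good for $s$. If $Z_s$ has genus $0$, then all the indices are good for $s$. Indeed, $\PM(Z_s^\partial)$ is then a pure braid group on at least two strands, $t_s$ is the full twist, and we can take for $\theta_s$ the linking number of two strands.

Suppose that the proposition fails. Then $k \ge 3$, or $k=2$ and one of $Z_+,Z_-$ has genus $0$. In both cases some index $i$ is good for both sides. Shrink $K_i$ so that $\theta_+$ and $\theta_-$ are defined. For $x \in K_i$, represent $\psi(x)$ by a homeomorphism that fixes $C$ pointwise. Cutting along $C$, we get elements $x_+ \in \tilde K_{i,+}$ and $x_- \in \tilde K_{i,-}$. The kernel of the homomorphism which glues the cut surface back together is generated by the elements $\tau_{\delta^+}\tau_{\delta^-}^{-1}$, where $\delta^\pm$ are the two copies of a circle $\delta \in C$ (see \cite[Theorem 3.18]{FarMar}). So the pair $(x_+,x_-)$ is well defined up to a power of $(t_+,t_-^{-1})$, and
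\[
\theta(x)=\theta_+(x_+)+\theta_-(x_-)
\]
defines a homomorphism $\theta: K_i \to \Q$.

Take for $x$ a positive power of $\tau_{c_i}$ that lies in $K_i$ and whose image is a multitwist. This multitwist is along $\Phi(c_i) \subset C$, so $\theta(x)$ is the exponent of $\tau_\gamma$ in it. The exponent is non-zero because $\gamma \in \Phi(c_i)$. This contradicts Lemma 8.1. \qed

\bigskip\noindent
We now fix a system of circles in $\Sigma$. Let $\Theta$ be the graph of a prism over a polygon with $\rho-1$ sides, drawn on the equator $\S^2$ of $\S^3$. It has $2\rho-2$ vertices and $3\rho-3$ edges, so the boundary of a regular neighborhood of $\Theta$ in $\S^3$ is a closed surface of genus $\rho$. Each edge $e$ gives a meridian circle $a_e$ of this surface. Each face $F$ gives a circle $b_F$, namely the intersection of the surface with $F \subset \S^2$. We identify $\Sigma$ with this surface, from which some small disks disjoint from these circles have been removed. The following properties are read off from the prism.
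\begin{itemize}
\item[(a)]
The $a_e$ are pairwise disjoint, and so are the $b_F$. The circles $a_e$ and $b_F$ cross once if $e$ is an edge of $F$, and are disjoint otherwise.
\item[(b)]
Each edge lies in two faces, and these two faces have no other edge in common.
\item[(c)]
For $e \neq e'$, the complement of $a_e \cup a_{e'}$ in $\Sigma$ is connected, because $\Theta$ stays connected when two edges are deleted.
\end{itemize}

\bigskip\noindent
{\bf Corollary 10.} {\it Let $a$ be a non-separating circle of $\Sigma$ such that $\Phi(a) \neq \emptyset$. Then
\[
(\rho-1)\,|\Phi(a)| \le \rho'-1\,.
\]}

\noindent
{\bf Proof.} The surface $\Sigma_a$ contains two disjoint subsurfaces of genus $2$, one having $a^+$ and the other having $a^-$ as a boundary component. By Proposition 9, every component of $\Sigma' \setminus \Phi(a)$ has positive genus. So $\rho' \ge 2$, and the circles of $\Phi(a)$ remain essential and pairwise non-isotopic when the punctures of $\Sigma'$ are forgotten. Thus forgetting the punctures does not change $|\Phi(a)|$, and we may assume that $\Sigma'$ has none.

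Let $e \neq e'$ be two edges of $\Theta$. By (c), cutting $\Sigma$ along $a_e \cup a_{e'}$ gives a connected surface of genus $\rho-2 \ge 6$. It contains three disjoint subsurfaces of genus $2$ having respectively $a_e^+$, $a_e^-$ and $a_{e'}^+$ as a boundary component. By Proposition 9, $\Phi(a_e)$ and $\Phi(a_{e'})$ have no circle in common. Each $\Phi(a_e)$ has $|\Phi(a)|$ elements by Proposition 3.2. Hence the union of the $\Phi(a_e)$ is a multicurve with $(3\rho-3)|\Phi(a)|$ circles, and this number is at most $3\rho'-3$. \qed

\bigskip\noindent
Corollary 10 says nothing when the $f_a$ have finite order. That situation is handled by the next lemma.

\bigskip\noindent
{\bf Lemma 11.} {\it Assume that $\psi$ is non-trivial, and that $f_a$ has finite order for $a$ non-separating. Then $\rho' \ge 2$ and $4\rho'+4 \ge 2^{3\rho-3}$.}

\bigskip\noindent
{\bf Proof.} Observe first that
\[
f_a f_b \neq f_b f_a \quad \text{whenever $a$ and $b$ cross once.} \tag{$*$}
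\]
Otherwise the braid relation gives $f_a=f_b$. By Proposition 3.2, all the non-separating twists then have the same image. So the image of $\psi$ is cyclic, hence trivial by Proposition 3.3.

Choose $\rho$ disjoint one-holed tori in $\Sigma$, and two circles $x_i,y_i$ crossing once in the $i$-th of them. The integers $n$ such that $f_{x_i}^n$ commutes with $f_{y_i}$ form a subgroup $m\Z$ of $\Z$, which does not depend on $i$. We have $m \ge 2$, by $(*)$ and because $f_{x_i}$ has finite order. If $\prod_i f_{x_i}^{n_i}=1$, then $f_{x_i}^{n_i}$ commutes with $f_{y_i}$, thus $m$ divides $n_i$, for all $i$. So the finite abelian group generated by the $f_{x_i}$ maps onto $(\Z/m\Z)^\rho$. On the other hand, a finite abelian group of automorphisms of the Riemann sphere or of a complex torus is generated by three elements. By Proposition 6.4, it follows that $\rho' \ge 2$.

Now let $A$ be the finite abelian group generated by the $3\rho-3$ elements $f_{a_e}$. We claim that none of these elements lies in the subgroup generated by the others. Suppose that $f_{a_e}$ does. Let $F$ and $F'$ be the two faces that contain $e$, and set $u=f_{b_F}$ and $u'=f_{b_{F'}}$. We can write $f_{a_e}=vw$, where $v$ is a product of powers of the $f_{a_{e'}}$ with $e' \neq e$ an edge of $F$, and $w$ is a product of powers of the $f_{a_{e'}}$ with $e'$ not an edge of $F$. By (a), $w$ commutes with $u$ and $v$. So the braid relation $f_{a_e} u f_{a_e}=u f_{a_e} u$ reads
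\[
w^2\, vuv = w\, uvu\,.
\]
Hence $w$, and therefore $f_{a_e}$, belongs to $\langle u,v \rangle$. But $u'$ commutes with $u$ by (a), and with $v$ by (a) and (b). So $u'$ commutes with $f_{a_e}$, which contradicts $(*)$ and proves the claim.

Adding the generators of $A$ one at a time thus gives a strictly increasing chain of subgroups, so $|A| \ge 2^{3\rho-3}$. By Propositions 6.4 and 6.5, we also have $|A| \le 4\rho'+4$. \qed

\bigskip\noindent
{\bf Proof of Theorem 1.} Set $N=2^{\rho-2}(2^{\rho-1}-1)$, so that $\rho' \le (\rho-1)N$. It suffices to show that $\varphi$ sends every Dehn twist to a multitwist. Indeed, $\varphi$ then sends every multitwist to a multitwist. Moreover, its image lies in $\PM(\Sigma')$, because $\PM(\Sigma)$ is generated by twists. So Theorem 5 applies.

We first simplify the two surfaces. Replacing the punctures of $\Sigma$ by boundary circles gives a group which maps onto $\PM(\Sigma)$, and every twist is the image of a twist. Gluing a once-punctured disk to each boundary component of $\Sigma'$ gives a homomorphism defined on $\MM(\Sigma')$ whose kernel is generated by the boundary twists. An element whose image is a multitwist is therefore a multitwist. So we may assume that $\Sigma$ has no puncture and that $\Sigma'$ has no boundary.

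If $\Sigma'$ is not hyperbolic, then $\MM(\Sigma')$ has order $\le 2$ or is isomorphic to $\SL_2(\Z)$, whose commutator subgroup is free. These groups have no non-trivial perfect subgroup, thus $\varphi$ is trivial. So we assume that $\Sigma'$ is hyperbolic, and we use the above notation with $\psi=\varphi$. By Proposition 3.2, one of the following two cases holds for all the non-separating circles $a$ at once.

\bigskip\noindent
{\bf Case 1:} $\Phi(a)$ is empty.

\bigskip\noindent
Here $f_a$ has finite order. We have
\[
4\rho'+4 \le (\rho-1)\,2^{\rho}(2^{\rho-1}-1)+4 < (\rho-1)\,2^{2\rho-1} \le 2^{3\rho-3}\,,
\]
so $\psi$ is trivial by Lemma 11.

\bigskip\noindent
{\bf Case 2:} $\Phi(a)$ is not empty.

\bigskip\noindent
By Corollary 10, we have $|\Phi(a)| \le (\rho'-1)/(\rho-1)<N$. The group $\psi(\MM(\Sigma_a))$ centralizes $f_a$, so $\MM(\Sigma_a)$ permutes the circles of $\Phi(a)$. Since $\Sigma_a$ has genus $\rho-1$, Theorem 4 shows that this action is trivial. Since $\MM(\Sigma_a)$ has no subgroup of index $2$, we obtain:
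\[
\psi(\MM(\Sigma_a)) \text{ preserves each circle of $\Phi(a)$ and each of its sides.} \tag{$**$}
\]
Note that $\psi(\MM(\Sigma_a))$ contains $f_a$.

We show that $f_a$ is a multitwist. Let $Z$ be a component of $\Sigma' \setminus \Phi(a)$, and let $s$ be a puncture of $Z$ which is a side of a circle of $\Phi(a)$. By $(**)$, $\MM(\Sigma_a)$ acts on $Z$ and fixes $s$. The class $f_Z \in \MM(Z)$ induced by $f_a$ has finite order, and we must prove that it is trivial.

Since $\rho-1 \ge 6$, there are two disjoint subsurfaces $Y_+,Y_- \subset \Sigma_a$ of genus $3$ such that $a^\pm$ is a boundary component of $Y_\pm$. Let $H_\pm$ be the image of $\MM(Y_\pm)$ in $\MM(Z)$. These two groups are perfect, they commute, and both contain $f_Z$. Let $C$ be a maximal multicurve of $Z$ preserved by $H_+H_-$, possibly empty, and let $Z'$ be the component of $Z \setminus C$ that contains $s$. The group $H_+H_-$ preserves $Z'$, and preserves no non-empty multicurve in it. By Lemma 7, one of $H_+,H_-$ has a virtually cyclic image $H'$ in $\MM(Z')$.

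An infinite virtually cyclic group maps onto $\Z$ or onto the infinite dihedral group, so it is not perfect. Thus $H'$ is finite. It fixes $s$, so it is cyclic by Proposition 6.4, and, being perfect, it is trivial. Hence $f_Z$ induces the trivial class on $Z'$.

Realize $f_Z$ by a hyperbolic isometry of $Z^\circ$, and $C$ by geodesics. The isometry restricts to a finite order homeomorphism of $Z'$ which is isotopic to the identity. Since $\chi(Z'^\circ)<0$, this restriction is the identity. An isometry of a connected surface which fixes a non-empty open set pointwise is the identity, so $f_Z=1$. This holds for every $Z$, thus $f_a$ is a multitwist along $\Phi(a)$.

It remains to consider a separating circle $c$, possibly parallel to the boundary. Choose a subsurface $Y$ of genus $\ge 2$ with a boundary component isotopic to $c$. By Proposition 3.2, $\tau_c$ is a product of powers of twists along non-separating circles $x_1,\dots,x_l$ of $Y$. Let $L \subset H_1(\Sigma'^\circ;\Z)$ be the subgroup spanned by the circles of $\Phi(x_1),\dots,\Phi(x_l)$. Each $f_{x_j}$ is a multitwist along $\Phi(x_j)$, so it preserves $L$ and acts trivially on the quotient by $L$. The same is then true of $f_c$. On the other hand, $c$ lies in $\Sigma_{x_j}$ for all $j$, so $f_c$ acts trivially on $L$ by $(**)$.

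Therefore $f_c$ acts on $H_1(\Sigma'^\circ;\Z)$ as $1+\nu$, with $\nu^2=0$, and $f_c^m$ acts as $1+m\nu$, which is trivial modulo $m$. By Lemma 8.2 and Proposition 6.3, both $f_c^3$ and $f_c^4$ are multitwists. They commute, so $f_c=f_c^4f_c^{-3}$ is a multitwist. \qed

\end{document}
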